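\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\p{{\mathbb P}}
\newcommand\cC{{\mathcal C}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cS{{\mathcal S}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}

\title{Primitive subgroups of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

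\begin{document}

\begin{abstract}
A Borel subgroup of the plane Cremona group preserves a fibration. We study the groups at the other extreme, in every dimension. Let $G$ be a finitely generated group of birational transformations of a complex variety $X$, no finite index subgroup of which preserves a fibration. We prove that either $G$ is virtually cyclic, or $G$ is conjugate to a group of pseudo-automorphisms, or $X$ is an equivariant finite cover of a symmetric power of a variety $Y$ on which $G$ is highly transitive: any $m$ distinct points of $Y$ with Zariski dense orbits form a tuple with Zariski dense orbit in $Y^m$. In the last case, each power of $X$ has only finitely many periodic subvarieties dominating all factors, and they are determined by this description.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Lie--Kolchin theorem, a connected solvable linear group preserves a flag. In Cremona groups, fibrations take the place of subspaces. The classification of the Borel subgroups of $\Bir(\p^2)$ by Furter and Hed\'en \cite{FH} starts from the fact that each of them preserves a pencil of rational curves. Invariant fibrations are also the main tool of Regeta, Urech and van Santen \cite{RUS} in higher dimension. Any such induction ends with the \emph{primitive} groups, which preserve no fibration. For surfaces, these are studied through an action on a hyperbolic space \cite{Cantat2011,Urech}. That method is specific to dimension $2$.

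A primitive group of permutations of a finite set which contains a transposition is the whole symmetric group. We prove a birational theorem of the same kind, in all dimensions. The transposition is replaced by the assumption that the elements of the group contract unboundedly many hypersurfaces.

All varieties are irreducible and defined over $\C$. Let $G$ be a finitely generated subgroup of $\Bir(X)$. It \emph{preserves a fibration} if it stabilises a subfield $\C(B)\subseteq\C(X)$ with $0<\dim B<\dim X$. It is \emph{regularisable} if it acts by automorphisms on some variety birational to $X$. It is \emph{pseudo-regularisable} if it acts by isomorphisms in codimension one on some normal quasi-projective variety birational to $X$. By a theorem of Cantat and Cornulier \cite{CC}, this happens exactly when the number of hypersurfaces contracted by the elements of $G$, on a smooth projective model, is bounded.

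The group $G$ acts diagonally on $X^m$. A \emph{relation} is a closed subvariety of $X^m$ which dominates every factor. The group permutes the relations, and we call a relation \emph{periodic} if its orbit is finite. Let $X^\circ$ be the set of points of $X$ at which all elements of $G$ are local isomorphisms and whose orbit is Zariski dense. If $\C(X)^G=\C$, then $X^\circ$ contains the very general point of $X$ \cite{BGR}. We call $G$ \emph{highly transitive} on $X$ if $X^\circ\neq\emptyset$ and if, for every $m$, every tuple of $m$ distinct points of $X^\circ$ has a Zariski dense orbit in $X^m$. No genericity is required of the tuple itself.

\begin{theorem}[Main Theorem]\label{main}
Let $G$ be a finitely generated subgroup of $\Bir(X)$. At least one of the following assertions holds:
\begin{enumerate}
\item\label{c1} a finite index subgroup of $G$ preserves a fibration;
\item\label{c2} $G$ is pseudo-regularisable;
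\item\label{c3} $G$ is virtually cyclic;
\item\label{c4} there are a birational action of $G$ on a variety $Y$ of dimension at least $2$, an integer $s\ge1$, and a dominant, generically finite, equivariant map
\[ \varphi\colon X\dashrightarrow\Sym^s(Y), \]
such that $G$ is highly transitive on $Y$. Moreover, for every $m$, each periodic relation in $Y^m$ is defined by equations of the form $y_i=y_j$.
\end{enumerate}
\end{theorem}

In case \eqref{c4} we have $\dim X=s\dim Y$, so $s=1$ if $\dim X$ is prime. The following table shows typical subgroups of $\Bir(\p^n)$, $n\geq 2$. Here $f=(x_1x_2,\,x_2+1,\,x_3,\dots,x_n)$; the last line is checked in Example~\ref{example}.

\medskip
\centerline{
\begin{tabular}{|c|c|c|}
\hline
Group & Case & Invariant relations\\
\hline
triangular groups & \eqref{c1} & $x_n=x_n'$\\
\hline
$\PGL_{n+1}(\Z)$ & \eqref{c2} & collinear triples\\
\hline
$\GL_n(\Z)$, acting by monomials & \eqref{c2} & $x'=x^k$, \ $x''=xx'$\\
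\hline
$\langle g\rangle$ & \eqref{c3} & $x'=g^k(x)$\\
\hline
$\langle\PGL_{n+1}(\Z),f\rangle$ & \eqref{c4} & diagonals only\\
\hline
\end{tabular}}
\medskip

\begin{corollary}\label{cor}
Assume that $G$ satisfies none of \eqref{c1}, \eqref{c2}, \eqref{c3}.
\begin{enumerate}
\item[(a)] For each $m$, there are only finitely many periodic relations in $X^m$. The orbits of the points of $(X^\circ)^m$ have only finitely many different closures.
\item[(b)] The dominant rational self-maps of $X$ which commute with some finite index subgroup of $G$ form a finite group.
\end{enumerate}
\end{corollary}

Invariant subvarieties of products were classified by Medvedev and Scanlon \cite{MS} for polynomials in one variable. See Pakovich \cite{Pakovich} for rational functions in one variable, and Zhang \cite{Zhang} for general endomorphisms of $\p^k$. In arbitrary dimension, the general structure theory comes from the Zilber dichotomy. It is due to Chatzidakis and Hrushovski for one map (see \cite{CH}), and to Moosa and Scanlon \cite{MoSc} for several. At best, that theory reduces all relations to correspondences in $X\times X$. It does not determine the correspondences, and in the parallel theory of differential equations there can be infinitely many \cite{FS}.

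The main new step here is Theorem~\ref{finite}, which shows that in our setting there are finitely many. A second new ingredient is a short argument with divisors which excludes relations between three or more points (Proposition~\ref{binary}). Section~\ref{s:minimal}, on the other hand, is a geometric version of known model-theoretic arguments. We include proofs to keep the paper self-contained.

Our method gives no information in case \eqref{c2}, and we do not classify the correspondences in case \eqref{c3}. In particular, we leave the following question open.

\begin{question}
Assume that $G$ is pseudo-regularisable and satisfies neither \eqref{c1} nor \eqref{c3}. Does \eqref{c4} hold, unless $G$ lies in an algebraic subgroup of $\Bir(X)$ or comes, up to finite covers, from an affine action on a torus or an abelian variety?
\end{question}

Here is the plan of the proof. In Section~\ref{s:split} we attach to a non-pseudo-regularisable action a canonical set of divisorial valuations. Section~\ref{s:minimal} reduces primitive actions to minimal ones, and Section~\ref{s:binary} reduces relations to correspondences. Sections~\ref{s:functions} and~\ref{s:ends} contain lemmas on invariant functions and on ends of groups, which are combined in Section~\ref{s:finite}. The results stated above are deduced in Section~\ref{s:proof}.

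\section{Split orbits of divisors}\label{s:split}

From now on $G$ is a finitely generated group. A \emph{$G$-variety} is a variety $X$ with a homomorphism $G\to\Bir(X)$, which need not be injective. A \emph{factor} of $X$ is a dominant equivariant rational map $X\dashrightarrow B$. If this map is generically finite, $X$ is a \emph{finite cover} of $B$. Relations in a product of different $G$-varieties are defined as in the introduction. A \emph{correspondence} is a relation $C\subseteq X\times X'$ whose two projections $\pi_1,\pi_2$ are generically finite.

To \emph{shrink} $G$ is to replace it by a group $G'$ equipped with a homomorphism $G'\to G$ with finite kernel and image of finite index. The group $G'$ is again finitely generated. After shrinking, the group acts on any given periodic relation, on a dominant component of a fibre product of finite covers, and on the Galois closure of a finite cover. Two $G$-varieties are \emph{isogenous} if they have a common finite cover after shrinking.

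\begin{definition}
A $G$-variety $X$ of positive dimension is primitive if, even after shrinking, it has no factor $B$ with $0<\dim B<\dim X$. It is minimal if, even after shrinking, all its finite covers are primitive.
\end{definition}

Taking fibre products, one sees that minimality is invariant under isogeny.

Let $\cD(X)$ be the set of divisorial valuations of $\C(X)$, normalised to have value group $\Z$. Let $H=H(X)\subseteq\cD(X)$ be the set of prime divisors of a smooth projective model. Passing to another normal model changes $H$ by a finite set. In particular, the symmetric difference $gH\triangle H$ is finite for all $g\in G$. This is the commensurating action studied in \cite{CC}.

\begin{definition}
An orbit $O\subseteq\cD(X)$ is split if $O\cap H$ and $O\smallsetminus H$ are both infinite. We write $\cS(X)$ for the union of the split orbits, and $\cE(X)\supseteq\cS(X)$ for the union of the orbits $O$ such that $O\cap H$ is infinite. The $G$-variety $X$ is wild if $\cS(X)\neq\emptyset$.
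\end{definition}

\begin{lemma}\label{orbits}
Only finitely many orbits meet both $H$ and its complement. Hence $\cS(X)$ consists of finitely many orbits, and the model can be chosen so that $\cE(X)\smallsetminus\cS(X)\subseteq H$. Moreover, $X$ is wild if and only if the action is not pseudo-regularisable.
\end{lemma}

\begin{proof}
An orbit which meets $H$ and its complement meets $gH\triangle H$ for one of finitely many generators $g$. This proves the first assertion. It follows that only finitely many elements of $\cE(X)\smallsetminus\cS(X)$ lie outside $H$, and we can extract them by blowing up.

If there is no split orbit, then $H$ differs by a finite set from an invariant set $H_0$. Take a model on which all elements of $H_0$ appear, and remove its other prime divisors. On the resulting open set, $G$ acts by isomorphisms in codimension one. Conversely, a pseudo-regularisation provides such a set $H_0$, and then no orbit is split.
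\end{proof}

A finite cover $\pi\colon X'\dashrightarrow X$ induces an equivariant surjection $\pi\colon\cD(X')\to\cD(X)$ with finite fibres. Normalising $X$ in $\C(X')$ shows that
\begin{equation}\label{comm}
\pi^{-1}(H(X))\,\triangle\,H(X')\quad\text{is finite.}
\end{equation}

\begin{lemma}\label{covers}
\begin{enumerate}
\item Shrinking $G$ changes neither $\cS(X)$ nor $\cE(X)$.
\item For a finite cover $\pi\colon X'\dashrightarrow X$ we have $\cS(X')=\pi^{-1}\cS(X)$ and $\cE(X')=\pi^{-1}\cE(X)$. The cover is unramified at every valuation in $\cE(X')$.
\end{enumerate}
In particular, wildness is invariant under isogeny.
\end{lemma}

\begin{proof}
(1) It suffices to treat a normal subgroup $G_0$ of finite index. A $G$-orbit is a finite union of $G_0$-orbits, which $G$ permutes transitively. Since each $gH\triangle H$ is finite, one of them has infinite intersection with $H$ if and only if all of them do. The same holds for the complement of $H$.

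(2) The two equalities follow from \eqref{comm}. The ramification index is constant on orbits, and it equals $1$ on all but finitely many elements of $H(X')$.
\end{proof}

\begin{lemma}\label{products}
Let $Y_1,\dots,Y_r$ be $G$-varieties. Their product is wild if and only if some $Y_i$ is wild. Each valuation in $\cS(Y_1\times\dots\times Y_r)$ is nontrivial on exactly one of the fields $\C(Y_i)$.
\end{lemma}

\begin{proof}
We use a product of smooth projective models. If $v\in\cD(Y_i)$ is given by a prime divisor $E$ on some model of $Y_i$, let $v^{(i)}$ be the valuation given by $E\times\prod_{j\ne i}Y_j$. It is trivial on $\C(Y_j)$ for $j\neq i$. The map $v\mapsto v^{(i)}$ is injective and equivariant, and $v^{(i)}$ lies in $H$ if and only if $v\in H(Y_i)$.

The remaining elements of $H$ are the prime divisors which dominate every factor. Each $g\in G$ is a local isomorphism at the generic point of such a divisor, so these divisors form an invariant set. The split valuations of the product are therefore exactly the $v^{(i)}$ with $v\in\cS(Y_i)$.
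\end{proof}

\section{Any primitive wild variety is isogenous to a power of a minimal one}\label{s:minimal}

We use Weil's regularisation theorem in the following form: a subgroup of $\Bir(X)$ is regularisable if the graphs of its elements have bounded degree in a projective embedding of $X\times X$ (see \cite{Weil} and \cite[\S2]{Cantat2014}). For a single map, the next lemma is contained in \cite{BMS,KM}.

\begin{lemma}\label{bounded}
Let $X$ be a primitive $G$-variety which is not regularisable, and let $T$ be any $G$-variety. Then every invariant rational function on $X\times T$ belongs to $\C(T)$.
\end{lemma}

\begin{proof}
Set $K=\C(X)$ and $n=\dim X$. Suppose that $\psi\notin\C(T)$ is invariant. Its differential along $X$ is nonzero. Write it as
\[ d_X\psi=\sum_{i=1}^e h_i\,\omega_i,\qquad \omega_i\in\Omega^1_{K/\C},\quad h_i\in\C(X\times T), \]
with $e\geq1$ minimal. The $\omega_i$ are linearly independent over $K$, and so are the $h_i$. The $K$-span $E$ of the $\omega_i$ depends only on $\psi$, so it is $G$-stable.

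For general $\tau=(t_1,\dots,t_e)\in T^e$, the matrix $(h_i(\cdot,t_j))$ is invertible. Hence the differentials of the functions $\psi(\cdot,t_j)$ form a basis of $E$. The $G$-stable field $\{u\in K\mid du\in E\}$ thus has transcendence degree $e$, and primitivity gives $e=n$. Consequently
\[ \Psi_\tau=(\psi(\cdot,t_1),\dots,\psi(\cdot,t_n))\colon X\dashrightarrow\C^n \]
is generically finite for general $\tau$.

Given $g\in G$, choose $\tau$ so that both $\tau$ and $g\tau$ are general. Then $\Psi_{g\tau}\circ g=\Psi_\tau$. The graph of $g$ is therefore an irreducible component of the locus $\Psi_\tau(x)=\Psi_{g\tau}(x')$. The degrees of these equations are bounded independently of $g$. By the theorems of B\'ezout and Weil, the action is regularisable, which is a contradiction.
\end{proof}

A \emph{covering family of dimension $d<\dim X$} consists of a $G$-variety $B$ and an invariant relation $Z\subseteq X\times B$ whose general fibres $Z_b$ are irreducible, pairwise distinct, and of dimension $d$. The diagonal is a covering family of dimension $0$. Any invariant relation $Z\subsetneq X\times T$ gives a covering family of dimension $\dim Z-\dim T$. To see this, replace $\C(T)$ by its algebraic closure in $\C(Z)$, and then $T$ by its image in the Chow variety of $X$.

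Call a covering family \emph{maximal} if its dimension is as large as possible, shrinking being allowed. The next proof uses the jet argument of Pillay and Ziegler \cite{PZ}, which goes back to Campana and Fujiki.

\begin{lemma}\label{web}
Let $X$ be primitive and not regularisable, even after shrinking. If $Z\subseteq X\times B$ is a maximal covering family, then $Z\to X$ is generically finite.
\end{lemma}

\begin{proof}
Let $n=\dim X$ and let $d$ be the dimension of the family. Let $W$ be the component of
\[ Z\times_BZ=\{(x,y,b)\mid x,y\in Z_b\} \]
which dominates $B$. Suppose that infinitely many $Z_b$ pass through a general point $x$. Then the image of $W$ in $X\times X$ is an invariant relation whose fibres have dimension greater than $d$. By maximality, $W$ dominates $X\times X$.

Two distinct irreducible subvarieties through a point have distinct jets of some order at this point. By noetherianity, there is an integer $k$ such that a general $(x,b)\in Z$ is determined by $x$ and the $k$-jet of $Z_b$ at $x$.

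Let $F$ be the bundle of $k$-jets of local coordinate systems on the smooth locus of $X$; it is a $G$-variety. Let $\Gr$ be the Grassmannian containing the ideals of the $k$-jets of smooth $d$-dimensional germs in $(\C^n,0)$, with the trivial action of $G$. Reading the jet of $Z_b$ in coordinates gives an invariant map $j\colon F\times_XZ\dashrightarrow\Gr$. Let $V_0\subseteq F\times\Gr$ be the closure of the set of points $(p,j(p,b))$. By the choice of $k$, we have $\dim V_0=\dim(F\times_XZ)$.

Let $V\subseteq V_0\times X$ be the closure of the set of points $(p,j(p,b),y)$ with $y\in Z_b$. It is irreducible and invariant, and
\[ \dim V\le\dim(F\times_XW)=\dim V_0+d. \]
It dominates $F\times X$, because $W$ dominates $X\times X$. The Chow coordinates of its fibres $V_{p,y}\subseteq\Gr$ give invariant rational functions on $F\times X$. By Lemma~\ref{bounded}, they do not depend on $y$. Hence $V=V_0\times X$, which contradicts $d<n$.
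\end{proof}

\begin{corollary}\label{dichotomy}
Let $Y$ be minimal and not regularisable, even after shrinking. For every $G$-variety $T$, each periodic relation $R\subsetneq Y\times T$ is generically finite over $T$.
\end{corollary}

\begin{proof}
Let $Z\subseteq Y\times B$ be a maximal covering family, of dimension $d$. By Lemma~\ref{web}, $Z$ is a finite cover of $Y$. It has the factor $B$, of dimension $\dim Y-d>0$. Minimality gives $d=0$, and we have $\dim R-\dim T\le d$.
\end{proof}

The following statement should be compared with \cite[Proposition 2.3]{MP}.

\begin{proposition}\label{power}
Let $X$ be primitive and wild. After shrinking, there are a Galois finite cover $\widetilde X\dashrightarrow X$ whose Galois group commutes with $G$, and a minimal wild factor $\widetilde X\dashrightarrow B$, such that $X$ is isogenous to a power of $B$.
\end{proposition}

\begin{proof}
Take a maximal covering family $Z\subseteq X\times B$. By Lemma~\ref{web}, $Z$ is a finite cover of $X$. Suppose that a finite cover of $B$ has a factor $B'$ with $0<\dim B'<\dim B$. Then $B'$ is a factor of a finite cover of $X$, and its fibres give a covering family of larger dimension. Hence $B$ is minimal.

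Let $\widetilde X$ be the Galois closure of $Z\to X$, with Galois group $\Gamma$. Shrink $G$ so that it acts on $\widetilde X$ and centralises $\Gamma$. Let $b\colon\widetilde X\dashrightarrow B$ be the induced map, and let $R\subseteq B^{|\Gamma|}$ be the closure of the image of $(b\circ\gamma)_{\gamma\in\Gamma}$. The field $\C(R)^\Gamma$ defines a factor of $X$ of dimension $\dim R>0$. By primitivity, $\widetilde X$ is a finite cover of $R$. So $R$ is wild.

If $B$ were regularisable after shrinking, then $R$ would be too. Thus Corollary~\ref{dichotomy} applies to $B$. Choose a maximal set of coordinates for which the projection $R\to B^r$ is dominant. By the corollary, every other coordinate is algebraic over these, so $R$ is a finite cover of $B^r$. Finally, $B$ is wild by Lemmas~\ref{covers} and~\ref{products}.
\end{proof}

\section{Any relation between minimal wild varieties involves a correspondence}\label{s:binary}

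The equation $x''=xx'$ ties together three points of a torus, any two of which are independent. A single split valuation is enough to rule out all relations of this kind.

\begin{proposition}\label{binary}
Let $Y_1,\dots,Y_m$ be minimal wild $G$-varieties, and let $R\subsetneq Y_1\times\dots\times Y_m$ be a periodic relation. Then, for some $i\ne j$, the closure of the image of $R$ in $Y_i\times Y_j$ is a periodic correspondence.
\end{proposition}

\begin{proof}
Shrink $G$ so that $R$ is invariant. After projecting, we may assume that $R$ dominates the product of any $m-1$ factors. We have $m\geq2$. By Corollary~\ref{dichotomy}, $R$ is a finite cover of each of these products. It remains to prove that $m=2$.

By Lemmas~\ref{covers} and~\ref{products}, there is a valuation $w\in\cS(R)$. Let $I$ be the set of indices $i$ such that $w$ is nontrivial on $\C(Y_i)$. The same lemmas show that every subset of $\{1,\dots,m\}$ with $m-1$ elements contains exactly one element of $I$. In particular there is some $i\in I$. Omitting $i$, we find a second element $j\in I$. If $m\ge3$, omitting a third index gives a subset containing both $i$ and $j$, which is impossible.
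\end{proof}

\section{Functions invariant under correspondences}\label{s:functions}

In this section $Y$ is a minimal wild $G$-variety, which we take smooth and projective. A factor of $Y$ of positive dimension is isogenous to $Y$, hence wild. Therefore
\begin{equation}\label{nofactor}
\text{every regularisable factor of $Y$ is a point.}
\end{equation}
In particular $\C(Y)^G=\C$. Moreover, $G$ acts by automorphisms on the image of the Albanese map of $Y$, so this image is a point. Hence $\Pic(Y)$ is finitely generated.

Let $\cC$ be any set of correspondences in $Y\times Y$. We write $\C(Y)^{\cC}$ for the field of functions $u$ such that $u\circ\pi_1=u\circ\pi_2$ on every $C\in\cC$. A function $u\neq0$ is an \emph{eigenfunction} of $\cC$ if, on every $C\in\cC$, the ratio $(u\circ\pi_1)/(u\circ\pi_2)$ is a constant $c_C(u)$. The rank of a subgroup of $\C(Y)^*$ will always be computed modulo $\C^*$.

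The next two lemmas follow the method of Darboux and Jouanolou, as used by Cantat \cite{Cantat2010} for maps and by Bell, Moosa and Topaz \cite{BMT} for correspondences.

\begin{lemma}\label{eigen}
If the group of eigenfunctions of $\cC$ has infinite rank, then $\C(Y)^{\cC}\ne\C$.
\end{lemma}

\begin{proof}
Take $\dim Y+1$ eigenfunctions which are multiplicatively independent modulo constants. They are algebraically dependent. This gives a linear relation $\sum_{i=1}^r a_iu_i=0$, with $a_i\in\C^*$, between pairwise nonproportional eigenfunctions. Choose such a relation with $r\geq2$ minimal. Pulling it back to $C\in\cC$ by $\pi_1$, we obtain $\sum a_ic_C(u_i)u_i=0$. By minimality, $c_C(u_1)=c_C(u_2)$. Thus $u_1/u_2$ is a nonconstant element of $\C(Y)^{\cC}$.
\end{proof}

A subset $D\subseteq\cD(Y)$ is \emph{saturated} for $\cC$ if $\pi_1^{-1}(D)=\pi_2^{-1}(D)$ in $\cD(C)$ for all $C\in\cC$.

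\begin{lemma}\label{darboux}
Assume that $\cC$ is finite and that $H$ contains infinitely many disjoint nonempty finite saturated sets. Then $\C(Y)^{\cC}\neq\C$.
\end{lemma}

\begin{proof}
View these sets as reduced divisors $D_1,D_2,\dots$ on $Y$. Let $M$ be the group of functions whose divisor is an integral combination of the $D_i$. Since $\Pic(Y)$ is finitely generated, $M$ has infinite rank.

Let $C\in\cC$. For all but finitely many $w\in H(C)$, both projections are unramified at $w$ and send $w$ into $H$. For such a $w$ and for every $u\in M$, saturation gives $w(u\circ\pi_1)=w(u\circ\pi_2)$. Hence the divisor of $(u\circ\pi_1)/(u\circ\pi_2)$ lies in a finitely generated group which does not depend on $u$. As $\cC$ is finite, all these divisors vanish on a subgroup of $M$ of infinite rank. Lemma~\ref{eigen} now applies.
\end{proof}

\begin{lemma}\label{units}
If $u\in\C(Y)^*$ satisfies $v(u)=0$ for all $v\in\cE(Y)$, then $u$ is constant.
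\end{lemma}

\begin{proof}
The set $H$ contains only finitely many finite orbits. Otherwise Lemma~\ref{darboux}, applied to the graphs of generators of $G$, would give a nonconstant invariant function. Together with Lemma~\ref{orbits}, this shows that $H\smallsetminus\cE(Y)$ is finite.

The functions in the statement therefore form a $G$-stable group which is finitely generated modulo $\C^*$. They span a finitely generated $G$-stable algebra. Its spectrum is a factor of $Y$ on which $G$ acts by automorphisms, so it is a point by \eqref{nofactor}.
\end{proof}

\section{Almost invariant subsets of $G$}\label{s:ends}

This section contains only group theory. The arguments belong to the theory of ends of pairs of groups; see \cite{SS} for related results on commensurators.

Fix a finite symmetric generating set of $G$, and consider the Cayley graph in which $g$ is joined to $g\sigma$ for each generator $\sigma$. If $P$ is a subgroup, a subset of $G$ is \emph{$P$-finite} if it lies in finitely many cosets $Pg$. Equivalently, it lies in a bounded neighbourhood of $P$. For $A\subseteq G$, let $A^c$ be its complement and let $\partial A$ be the set of endpoints of the edges joining $A$ to $A^c$.

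\begin{lemma}\label{ends}
Let $P\subseteq\Lambda$ be subgroups of $G$ with $[\Lambda:P]=\infty$. Let $A\subseteq G$ satisfy the following conditions:
\begin{enumerate}
\item[(a)] $\partial A$ is $P$-finite;
\item[(b)] neither $A$ nor $A^c$ is $P$-finite;
\item[(c)] $\lambda A\triangle A$ is $P$-finite for each $\lambda\in\Lambda$.
\end{enumerate}
Then $\Lambda$ has finite index in $G$. If moreover $P$ is finite, then $G$ is virtually cyclic.
\end{lemma}

\begin{proof}
Write $N_r$ for the $r$-neighbourhood of $\Lambda$, and choose $r$ with $\partial A\subseteq N_r$. Each connected component of $G\smallsetminus N_r$ lies in $A$ or in $A^c$. Each of them contains a vertex at distance $r+1$ from $\Lambda$, so $\Lambda$ permutes them with finitely many orbits. Call a component \emph{deep} if it is not $\Lambda$-finite. There is $r'\ge r$ such that every vertex outside $N_{r'}$ lies in a deep component.

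Suppose that $[G:\Lambda]=\infty$. Then there is a deep component $D$, and by symmetry we may assume that $D\subseteq A$. For $\lambda\in\Lambda$, the deep component $\lambda D$ lies in $\lambda A$. By (c) it meets $A$, so it lies in $A$. Thus $\Lambda g\subseteq A$ for a fixed $g\in D$. Every point of $N_{r'}$ is at bounded distance from $\Lambda g$. So every point of $N_{r'}\cap A^c$ is at bounded distance from $\partial A$, and $N_{r'}\cap A^c$ is $P$-finite by (a).

By (b), the set $A^c$ must then meet a deep component, and hence contain it. The same argument shows that $N_{r'}\cap A$ is $P$-finite. So $\Lambda$ is $P$-finite, which contradicts $[\Lambda:P]=\infty$.

Now let $P$ be finite. By (c), the formula
\[ \tau(\lambda)=|A\smallsetminus\lambda A|-|\lambda A\smallsetminus A| \]
defines a homomorphism $\Lambda\to\Z$. Let $U$ be a ball containing the finite set $\partial A$. For all but finitely many $\lambda\in\Lambda$, the ball $\lambda U$ is disjoint from $U$, and so lies in $A$ or in $A^c$.

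Suppose that $\lambda U\subseteq A$. The connected set $A^c\cup U$ does not meet $\partial(\lambda A)\subseteq\lambda U$, so it lies in $\lambda A$ or in $\lambda A^c$. The first possibility is excluded by (b) and (c). Hence $\lambda A\subseteq A\smallsetminus U\subsetneq A$, and $\tau(\lambda)>0$. Likewise $\tau(\lambda)<0$ if $\lambda U\subseteq A^c$. Thus $\tau$ has finite kernel, so $\Lambda$ and $G$ are virtually cyclic.
\end{proof}

\section{Finiteness of the set of periodic correspondences}\label{s:finite}

We come to the central result of the paper.

\begin{theorem}\label{finite}
Let $Y$ be a minimal wild $G$-variety such that the image of $G$ in $\Bir(Y)$ is not virtually cyclic. Then $Y\times Y$ contains only finitely many periodic correspondences. Moreover, $Y$ is a finite cover of a $G$-variety whose only periodic self-correspondence is the diagonal.
\end{theorem}

We will need one deep result. If $V$ is a variety over a finitely generated field $k$ of characteristic zero, then the finite subgroups of $\Bir_k(V)$ have bounded order. This was proved by Prokhorov and Shramov \cite[Theorem 1.4]{PS} under a boundedness hypothesis on Fano varieties, which Birkar \cite{Birkar} later established.

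We keep the hypotheses of the theorem throughout this section, and we replace $G$ by its image in $\Bir(Y)$. Set $K=\C(Y)$, and let $\cC$ be the set of all periodic correspondences in $Y\times Y$. For each $C\in\cC$, Lemma~\ref{covers} gives
\begin{equation}\label{match}
\pi_1^{-1}\cS(Y)=\cS(C)=\pi_2^{-1}\cS(Y),\qquad \pi_1^{-1}\cE(Y)=\cE(C)=\pi_2^{-1}\cE(Y).
\end{equation}
By \eqref{comm}, we also know that
\begin{equation}\label{straddle}
\pi_1^{-1}(H)\,\triangle\,\pi_2^{-1}(H)\quad\text{is a finite subset of }\cD(C).
\end{equation}

For $v,v'\in\cS(Y)$, write $v\sim v'$ if there are $C\in\cC$ and $w\in\cS(C)$ with $\pi_1(w)=v$ and $\pi_2(w)=v'$. We then say that $C$ \emph{links} $v$ to $v'$. The relation $\sim$ is reflexive, symmetric and $G$-invariant. It is also transitive. Indeed, two valuations on $C$ and $C'$ lying over the same valuation of $Y$ have a common extension to a dominant component of $C\times_YC'$. The image of this component in $Y\times Y$ is a periodic correspondence.

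\begin{proposition}\label{classes}
The equivalence classes of $\sim$ are finite.
\end{proposition}

\begin{proof}
Suppose that some class is infinite, and let $\Lambda\subseteq G$ be its stabiliser. Since $\cS(Y)$ consists of finitely many orbits, the class contains a valuation $v$ such that $\Lambda v$ is infinite. Let $P$ be the stabiliser of $v$ in $G$. Then $P\subseteq\Lambda$ and $[\Lambda:P]=\infty$. Set
\[ A=\{g\in G\mid g^{-1}v\in H\}. \]

\underline{Step 1.} The set $A$ satisfies the hypotheses of Lemma~\ref{ends}.

A subset of $G$ is $P$-finite exactly when $g\mapsto g^{-1}v$ takes finitely many values on it. If $g\in\partial A$, then $g^{-1}v\in H\triangle\sigma H$ for some generator $\sigma$. This gives (a). Condition (b) says that the orbit of $v$ is split.

For (c), let $\lambda\in\Lambda$. Choose $C\in\cC$ and $w\in\cS(C)$ with projections $v$ and $\lambda v$. If $g\in A\triangle\lambda A$, then exactly one of the two projections of $g^{-1}w\in\cD(g^{-1}C)$ belongs to $H$. There are only finitely many correspondences $g^{-1}C$, because $C$ is periodic. By \eqref{straddle}, each of them has only finitely many valuations with this property. So $g^{-1}v$ takes finitely many values.

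It follows from Lemma~\ref{ends} that $\Lambda$ has finite index in $G$.

\underline{Step 2.} Every finitely generated subgroup $Q\subseteq P$ satisfies $K^Q\neq\C$.

Suppose that $C$ links $v$ to $v'$. A finite index subgroup of $P$ preserves $C$ and fixes each of the finitely many valuations of $C$ above $v$. This subgroup fixes $v'$. By symmetry, the stabilisers of $v$ and $v'$ are commensurable. Thus $\Lambda$ commensurates $P$, and all orbits of $P$ in $\Lambda v$ are finite.

The set $\Lambda v\cap H$ is infinite, by Step 1 and Lemma~\ref{covers}(1). By Lemma~\ref{orbits} applied to $Q$, it contains infinitely many $Q$-orbits, which are finite. We conclude by applying Lemma~\ref{darboux} to the graphs of generators of $Q$.

\underline{Step 3.} The group $P$ is finite.

For a subgroup $Q\subseteq G$, let $L_Q$ be the algebraic closure of $K^Q$ in $K$. This field does not change when $Q$ is replaced by a finite index subgroup. Among the finitely generated subgroups of $P$, choose $Q_0$ such that $L=L_{Q_0}$ has minimal transcendence degree. Step 2 gives $L\ne\C$. For every finitely generated $Q\subseteq P$ we have
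\[ L=L_{\langle Q_0,Q\rangle}\subseteq L_Q. \]
If $\lambda\in\Lambda$, then $Q=P\cap\lambda Q_0\lambda^{-1}$ has finite index in $\lambda Q_0\lambda^{-1}$. It is therefore finitely generated, and $\lambda(L)=L_Q\supseteq L$. The same holds for $\lambda^{-1}$, so $L$ is stable under $\Lambda$. Since $Y$ is primitive, $L=K$.

Hence $K$ is a finite extension of $K^Q$ for every finitely generated $Q\subseteq P$, and all these groups $Q$ are finite. The variety $Y$ and the elements of $G$ are defined over one finitely generated subfield of $\C$. By the theorem quoted above, the groups $Q$ have bounded order. So $P$ is finite.

The last assertion of Lemma~\ref{ends} now shows that $G$ is virtually cyclic, contrary to our hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
\underline{Step 1.} There is a finite cover $Y\dashrightarrow Y_1$ such that equivalent valuations have the same image in $\cD(Y_1)$.

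By Proposition~\ref{classes} and Lemma~\ref{orbits}, $G$ has finitely many orbits on the set of pairs $v\sim v'$. Hence there is a finite $G$-stable subset $\cC_1\subseteq\cC$ such that every such pair is linked by a member of $\cC_1$. By \eqref{straddle}, only finitely many classes meet both $H$ and its complement. So $H$ contains infinitely many classes. They are finite, and they are saturated by \eqref{match}.

Lemma~\ref{darboux} shows that the $G$-stable field $K_1=K^{\cC_1}$ is different from $\C$. By primitivity, $K/K_1$ is finite. Let $Y_1$ be a smooth projective model of $K_1$. Two valuations linked by a member of $\cC_1$ have the same restriction to $K_1$, as required.

\underline{Step 2.} The group of eigenfunctions of the whole set $\cC$ has infinite rank.

The $G$-variety $Y_1$ is minimal and wild. By Lemma~\ref{orbits}, we may assume that $\cE(Y_1)\smallsetminus\cS(Y_1)\subseteq H(Y_1)$. Let $M$ be the group of functions on $Y_1$ whose divisor is supported in the infinite set $\cS(Y_1)\cap H(Y_1)$. It has infinite rank, since $\Pic(Y_1)$ is finitely generated.

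Take $u\in M$, any $C\in\cC$, and $w\in\cE(C)$. Let $v_i\in\cE(Y_1)$ be the image of $\pi_i(w)$. There is no ramification, by Lemma~\ref{covers}, so
\[ w(u\circ\pi_i)=v_i(u),\qquad i=1,2. \]
If $w\in\cS(C)$, then $v_1=v_2$ by Step 1. Otherwise $v_1$ and $v_2$ both lie in $H(Y_1)\smallsetminus\cS(Y_1)$, and $v_1(u)=v_2(u)=0$. In both cases $(u\circ\pi_1)/(u\circ\pi_2)$ has order zero at $w$. After shrinking, $C$ is a minimal wild $G$-variety. By Lemma~\ref{units}, this ratio is constant.

\underline{Step 3.} Conclusion.

By Lemma~\ref{eigen}, the $G$-stable field $K^{\cC}$ is different from $\C$. By primitivity, it defines a finite cover $Y\dashrightarrow Y_0$. Each $C\in\cC$ is a dominant component of $Y\times_{Y_0}Y$, so $\cC$ is finite. Any periodic self-correspondence of $Y_0$ is the image of a member of $\cC$, and is therefore the diagonal.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

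Call a minimal wild $G$-variety \emph{reduced} if its only periodic self-correspondence is the diagonal.

\begin{lemma}\label{reduced}
Let $Y$ and $Y'$ be reduced.
\begin{enumerate}
\item Every periodic relation in $Y^m$ is defined by equations $y_i=y_j$.
\item There is at most one periodic correspondence in $Y\times Y'$. If it exists, it is the graph of a birational map.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Keep one coordinate from each set of coordinates which agree on the relation. By Proposition~\ref{binary}, the projection to the coordinates we have kept is dominant.

(2) Let $C,C'$ be two such correspondences, possibly equal. Each dominant component of $C\times_YC'$ gives a periodic self-correspondence of $Y'$, which must be the diagonal. So $C=C'$ is the graph of a rational map. Exchanging $Y$ and $Y'$ shows that this map is birational.
\end{proof}

\begin{lemma}\label{closure}
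For any $G$-variety $X$, the orbit closure of a point of $(X^\circ)^m$ is a finite union of periodic relations.
\end{lemma}

\begin{proof}
Each irreducible component of the closure contains a dense set of points of the orbit, and all elements of $G$ are local isomorphisms at these points. Hence $G$ permutes the components, and a normal subgroup $G_0$ of finite index preserves each of them. The $G$-orbit of a point of $X^\circ$ is a finite union of translates of its $G_0$-orbit. Since $X$ is irreducible, this $G_0$-orbit is dense. Thus every component dominates every factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that \eqref{c1}, \eqref{c2} and \eqref{c3} fail. Then $X$ is primitive and wild. Take $\widetilde X$ and $B$ as in Proposition~\ref{power}. Since $X$ is isogenous to a power of $B$, the kernel of the action on $B$ acts on $X$ through a finite group. So the image of the group in $\Bir(B)$ is not virtually cyclic. By Theorem~\ref{finite}, $B$ is a finite cover of a reduced variety $Y$. Curves are not wild, so $\dim Y\ge2$.

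Let $y_1,\dots,y_s\colon\widetilde X\dashrightarrow Y$ be the distinct Galois conjugates of the resulting map. They are equivariant. By Lemma~\ref{reduced}(1), the map $(y_1,\dots,y_s)$ to $Y^s$ is dominant. It descends to a dominant equivariant map
\[ \varphi\colon X\dashrightarrow\Sym^s(Y), \]
which is generically finite because $X$ is primitive.

So far we have shrunk $G$, and we now undo this. The homomorphism $\Bir(Y)\to\Bir(\Sym^sY)$ is injective, so an element acting trivially on $X$ acts trivially on $Y$. Hence a normal finite index subgroup $G_0$ of the original group $G$ acts on $Y$, and $\varphi$ is $G_0$-equivariant.

For $g\in G$, let $Y^g$ denote $Y$ with the action in which $h\in G_0$ acts as $ghg^{-1}$ does. This $G_0$-variety is reduced, and $\varphi\circ g\colon X\dashrightarrow\Sym^s(Y^g)$ is $G_0$-equivariant. Pass to a finite cover of $X$ on which the branches $y_1,\dots,y_s$ of $\varphi$ and the branches $y'_1,\dots,y'_s$ of $\varphi\circ g$ are all defined. For each $j$, the map $(y_1,\dots,y_s,y'_j)$ is not dominant, for dimension reasons. By Proposition~\ref{binary} and Lemma~\ref{reduced}(2), we have $y'_j=\theta_g\circ y_i$ for some $i$, where $\theta_g\in\Bir(Y)$ does not depend on $j$. Therefore
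\[ \varphi\circ g=\Sym^s(\theta_g)\circ\varphi. \]
This equation determines $\theta_g$. So $g\mapsto\theta_g$ is an action of $G$ on $Y$ extending that of $G_0$, and $\varphi$ is $G$-equivariant.

The periodic relations in $Y^m$ are given by Lemma~\ref{reduced}(1). We have $\C(Y)^G=\C$ by \eqref{nofactor}, so $Y^\circ\neq\emptyset$. High transitivity now follows from Lemma~\ref{closure}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(a) The maps
\[ X^m\dashrightarrow(\Sym^sY)^m\longleftarrow Y^{sm} \]
induce surjections with finite fibres between the sets of periodic relations. The periodic relations in $Y^{sm}$ correspond to the partitions of a set with $sm$ elements. So there are finitely many in $X^m$. The assertion on orbit closures follows from Lemma~\ref{closure}.

(b) The graphs of these maps are periodic relations in $X^2$, so the maps form a finite monoid. If $h$ is one of them, then $h^a=h^b$ for some $a<b$. Since $h$ is dominant, $h^{b-a}$ is the identity.
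\end{proof}

We finish by checking that all the values of $s$ and $\dim Y$ allowed by the theorem occur for subgroups of Cremona groups.

\begin{example}\label{example}
{\rm Let $n\ge2$, let $f=(x_1x_2,\,x_2+1,\,x_3,\dots,x_n)$, and let $G=\langle\PGL_{n+1}(\Z),f\rangle$. The iterate $f^k$ contracts the $k$ hyperplanes $x_2=0,-1,\dots,1-k$, so $G$ is not pseudo-regularisable. Finite index subgroups of $\PGL_{n+1}(\Z)$ are Zariski dense in $\PGL_{n+1}(\C)$. Hence the only proper periodic relation in $\p^n\times\p^n$ is the diagonal. It follows that $G$ is primitive. In Theorem~\ref{main} we must have $s=1$ and $\varphi$ birational, so $G$ is highly transitive on $\p^n$.

Now let $G$ act on $X=\Sym^s(\p^n)$, which is rational \cite{Mattuck}. This action is wild by Lemmas~\ref{covers} and~\ref{products}. The periodic relations in $X^2$ are the conditions that two cycles have at least $k$ points in common, for $0\le k\le s$. For $k<s$, any two general cycles are joined by a chain of such pairs. So no finite index subgroup preserves a fibration, and the action satisfies only assertion \eqref{c4} of Theorem~\ref{main}.}
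\end{example}

\end{document}
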